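\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumerate}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcounter{resultctr}
\newenvironment{resultbox}[1]{\refstepcounter{resultctr}%
\begin{tcolorbox}[colback=gray!10,colframe=gray!60,boxrule=0.6pt]%
\textbf{Result~\theresultctr~(#1)}\par\smallskip}{\end{tcolorbox}}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\ray}{ray}
\DeclareMathOperator{\del}{del}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
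\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SampleRow}{\textsc{Sample-Row}\xspace}
\newcommand{\Peel}{\textsc{Peel-Or-Certify}\xspace}
\newcommand{\Reduce}{\textsc{Reduce}\xspace}
\newcommand{\High}{\textsc{high}\xspace}
\newcommand{\Low}{\textsc{low}\xspace}

\title{Fully Dynamic Top Eigenvalue of Nonnegative Matrices\\ in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to maintain the largest eigenvalue of a nonnegative symmetric matrix, such as the adjacency matrix of a graph, while its entries change.
We give a procedure that replaces such a matrix by a much smaller one, keeps track of whether the largest eigenvalue exceeds a threshold, and makes only polylogarithmically many changes per update on average.
Applying it recursively, we obtain the following.
\begin{itemize}
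    \item A fully dynamic algorithm maintains a $(1\pm\eps)$-approximation of the largest eigenvalue in $n^{o(1)}$ amortized update time for every $\eps \geq n^{-o(1)}$.
    It reports any coordinate of an approximate top eigenvector in $n^{o(1)}$ time, and it is correct against an adaptive adversary.
    To our knowledge, subpolynomial update time was previously known for general graphs only with an $O(\log n)$ approximation factor.
    \item The same bounds hold for the top singular value of any nonnegative matrix.
    In particular, the top eigenvalue of a sum of terms $vv^\top$ with $v \geq 0$ can be maintained in $\nnz(v)\cdot n^{o(1)}$ time per inserted or deleted term.
    Adil and Saranurak (2025) allow signed vectors, but only decreasing updates and an oblivious adversary.
    \item Under the OMv conjecture, polynomial update time is necessary when $\eps = n^{-\Omega(1)}$, and also for the spectral radius of a directed graph.
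\end{itemize}
Our procedure adapts the notion of imbalance used by Mitrovi\'c and Pan (2026) for directed densest subgraph.
A thresholding step either certifies that the eigenvalue will stay large for many updates, or removes few edges and assigns an imbalance $z$ to every pair of vertices.
We then sample short walks at a rate proportional to $z + 1/z$.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $A$ be an $n \times n$ symmetric matrix with nonnegative entries, and let $\lambda(A)$ be its largest eigenvalue.
When $A$ is the adjacency matrix of a graph, $\lambda(A)$ is the \emph{spectral radius} of the graph.
It governs the epidemic threshold of a network~\cite{WCWF03}.
The corresponding eigenvector defines eigenvector centrality, and the top singular vectors of a directed graph give its hub and authority scores~\cite{Kle99}.

On a static matrix, the power method approximates $\lambda(A)$ within $1\pm\eps$ in near-linear time.
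We ask for the dynamic counterpart: \emph{can a $(1\pm\eps)$-approximation of $\lambda(A)$ be maintained in subpolynomial time per edge insertion or deletion?}
Four lines of work bear on this question.

\paragraph{Algebraic approaches.}
Dynamic algorithms for the characteristic polynomial and the matrix inverse~\cite{FS11,BNS19} apply to general matrices and reach high accuracy.
Their update times are superlinear in $n$.

\paragraph{Power-method approaches.}
In an unweighted graph, one update changes $\lambda(A)$ by at most $1$, and there are at most $n\lambda(A)/2$ edges.
Rerunning the power method every $\lceil\eps\lambda(A)\rceil$ updates therefore costs $n \cdot \poly(\log n/\eps)$ per update.
Adil and Saranurak~\cite{AS25} made the power method itself dynamic.
For a positive semidefinite (PSD) matrix under updates $A \gets A - vv^\top$, they achieve $\tO(\nnz(v))$ amortized time against an oblivious adversary.
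Their algorithm needs the matrix to decrease in the PSD order.

\paragraph{Density-based approaches.}
Kannan and Vinay~\cite{KV99} showed that the density of a directed densest subgraph (DDS) is within an $O(\log n)$ factor of the top singular value of the adjacency matrix.
Sawlani and Wang~\cite{SW20} maintain a $(1-\eps)$-approximate DDS in polylogarithmic update time.
Together, these give a fully dynamic $O(\log n)$-approximation of the spectral radius.

\paragraph{Sampling-based approaches.}
Spectral sparsifiers can be maintained in polylogarithmic time~\cite{ADKKP16}, but they preserve the Laplacian.
For the adjacency matrix, the resulting error bound scales with the maximum degree $\Delta$~\cite{Ste26}, while $\lambda(A)$ can be as small as $\sqrt{\Delta}$.
Moreover, even a perfect sparsifier has $\Omega(n)$ edges on which the eigenvalue still has to be computed.

The gap between $\Delta$ and $\sqrt{\Delta}$ comes from stars and other imbalanced subgraphs, which also defeat uniform sampling for DDS.
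Mitrovi\'c and Pan~\cite{MP26} recently overcame this obstacle for DDS in the streaming, parallel and sublinear-time settings.
They sample at a rate proportional to the imbalance, after a peeling step that either exhibits a dense subgraph or makes this rate affordable.
We adapt their notion of imbalance, and our answer to the question above has two analogous ingredients.

\subsection{Our results}
Our main tool is a procedure called \Reduce.
It works in phases of $k$ updates, and its output has size roughly $k$ regardless of the size of the input.
\begin{resultbox}{\Reduce, informal version of \cref{thm:reduce}}
Given a threshold $\theta$ and a phase length $k$, \Reduce does one of the following in near-linear total time:
\begin{itemize}
    \item It finds a vector certifying $\lambda(A) \geq (1-\eps)\theta$ throughout the next $k$ updates.
    \item It maintains, with $k \cdot \poly(\log n/\eps)$ changes in total, a nonnegative matrix whose top eigenvalue is on the same side of $\theta$ as $\lambda(A)$, up to an error of $\eps\theta$.
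\end{itemize}
\end{resultbox}

\subsubsection*{Applications}
The output of \Reduce is again a dynamic nonnegative matrix, so the procedure can be applied to its own output.
\begin{resultbox}{Top eigenvalue and eigenvector, \cref{thm:main}}
A $(1\pm\eps)$-approximation of $\lambda(A)$ can be maintained under arbitrary entry updates, with high probability and against an adaptive adversary, in amortized time
\[ 2^{O\left(\sqrt{\log n \,\cdot\, \log(\eps^{-1}\log n)}\right)}. \]
In the same time, one can read any coordinate of a nonnegative vector whose Rayleigh quotient is at least $(1-\eps)\lambda(A)$.
\end{resultbox}
The bound is $n^{o(1)}$ whenever $\eps \geq n^{-o(1)}$.
We assume that the nonzero entries lie in a polynomial range, and we make no assumption on degrees, expansion or the eigenvalue gap.
The eigenvector is kept implicit because one update can move it across the graph, for example when a heavy loop is added to the center of one of two large stars.

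\begin{resultbox}{Singular values and rank-one updates, \cref{cor:singular}}
The same guarantees hold for the top singular value and singular vectors of a nonnegative matrix.
For $\sum_i v_iv_i^\top$ with $v_i \geq 0$ and $\eps \geq n^{-o(1)}$, inserting or deleting a term $vv^\top$ takes $\nnz(v) \cdot n^{o(1)}$ amortized time.
\end{resultbox}

Finally, the range of $\eps$ cannot be extended, and the spectral radius of a non-symmetric matrix is out of reach.
\begin{resultbox}{Lower bounds, \cref{thm:lower}}
Under the OMv conjecture, accuracy $\eps = n^{-c}$ requires update time $n^{\Omega(c)}$ for $0<c\leq 10$.
Any multiplicative approximation of the spectral radius of a directed graph requires update time $n^{1-o(1)}$.
\end{resultbox}

\begin{table}[t]
\centering
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|c|l|}
\hline
Reference & Matrices & Updates & Approximation & Update time \\
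\hline
\cite{FS11,BNS19} & general & fully dynamic & high accuracy & superlinear in $n$ \\
\hline
Lazy recomputation & symmetric $0/1$ & fully dynamic & $1\pm\eps$ & $\tO(n)$ \\
\hline
\cite{KV99} with \cite{SW20} & $0/1$ & fully dynamic & $O(\log n)$ & $\poly\log n$ \\
\hline
\cite{AS25} & PSD & decreasing only & $1\pm\eps$ & $\tO(1)$ per nonzero \\
\hline
\textbf{Our work (\cref{thm:main})} & nonnegative & fully dynamic & $1\pm\eps$ & $n^{o(1)}$ \\
\hline
\end{tabular}
\caption{Dynamic algorithms for the top eigenvalue of a symmetric matrix, with $\eps$ constant.}
\end{table}

\subsection{Related work}
\paragraph{Schur-complement-based works.}
Durfee, Gao, Goranci and Peng~\cite{DGGP19} maintain the Schur complement of a Laplacian by random walks that stop at a growing set of terminals.
Chen, Goranci, Henzinger, Peng and Saranurak~\cite{CGHPS20} stack such structures while tracking the number of changes passed between levels, and obtain $n^{2/3+o(1)}$ time for effective resistances.
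We take both the walk representation and the recursion from these works.
Short walks were also used recently for dynamic effective resistances on expanders~\cite{PSYZ26}.

\paragraph{Sampling-based works.}
Static entrywise sampling with spectral-norm guarantees is studied in~\cite{AKL13,BKKS21}.
Rescaling a nonnegative matrix by an approximate Perron vector, so that Laplacian tools apply, is the approach of Ahmadinejad, Jambulapati, Saberi and Sidford~\cite{AJSS19} to static Perron--Frobenius problems.
After such a rescaling, our sampling rate is the familiar sum of inverse degrees.
Resampling as a defense against adaptive adversaries appears in~\cite{BBG22}.
Our rule for when to resample is a local push computation in the spirit of~\cite{ABC07}.

\paragraph{Related problems.}
Saha, Adiga, Prakash and Vullikanti~\cite{SAPV15} lower the spectral radius of a static graph by greedily deleting edges that lie on many walks.
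Our peeling uses a similar walk count as its potential.
Linear sketches approximate eigenvalues under arbitrary updates, with an additive error that depends on the Frobenius norm~\cite{AN13}.
There is also an applied literature on tracking eigenpairs of evolving graphs by perturbation and projection methods; see~\cite{EKKT26} and its references.

\subsection{An outline of our approach}
\cref{sec:framework} develops \Reduce, \cref{sec:dynamic} applies it recursively, and \cref{sec:lower} proves the lower bounds.
After scaling, the task is to decide approximately whether $\lambda(A) > 1$.

\subsubsection{Sampling by imbalance}
Call the endpoints of the updates in the current phase \emph{terminals}, and eliminate all other vertices.
The resulting matrix has one entry for each pair of terminals, equal to the total weight of the walks between them through non-terminals.
Its top eigenvalue is on the same side of $1$ as $\lambda(A)$, but it may be dense, and we need to sample it.

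For DDS, \cite{MP26} samples at a rate proportional to $\max(z,1/z)$, where $z^2$ is the ratio between the sizes of the two sides of the solution.
Equivalently, $z$ is the ratio between the two values in the normalized indicator vector of the solution.
An eigenvector has many different values, so no single $z$ will do.
Suppose instead that we know a positive vector $x$ with $Ax \leq x$.
We give the pair $(t,u)$ its own imbalance $z = x_u/x_t$, and sample the walks between $t$ and $u$ at a rate proportional to $z + 1/z$.
This turns out to mean running the same polylogarithmic number of random walks from every terminal.

\subsubsection{Adding peeling}
A vector $x$ as above exists only if $\lambda(A) \leq 1$.
If $\lambda(A)$ is larger, we cannot simply answer ``large'', because the next few deletions may destroy the reason for it.
In \cite{MP26}, a degree threshold either exposes a dense subgraph or shrinks the number of edges.
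We prove a statement of the same form for walks.
Consider the edges that carry a large share of all long walks.
If together they carry little, then the walks are spread out, and they yield a certificate that survives any $k$ deletions.
Otherwise, removing these few edges shrinks the total weight of the walks.
Unlike in \cite{MP26}, we repeat the step, polylogarithmically many times.
At the end we have a certificate or a vector $x$ for the remaining graph.
The removed edges are handed to the next level unchanged.

\subsubsection{Adaptive adversaries}
An adversary who sees our walks could delete exactly the sampled edges.
We therefore never edit the sample of a terminal in response to such a deletion.
We keep it until a deterministic monitor reports that the \emph{distribution} it came from may have changed, and then we replace all of it.
Each terminal is resampled only polylogarithmically many times.
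The adversary can only choose which generation of each row is in use, and restricting a matrix to some of its rows cannot increase its norm.

\subsection{Open problems}
Our algorithm is randomized and its bound is amortized.
We do not know whether it can be made deterministic or worst-case, or whether polylogarithmic update time is possible, as it is for DDS.
We also rely on nonnegativity throughout, and the fully dynamic problem for signed matrices remains open.

\section{Preliminaries}
\subsection{Definitions}
\paragraph{Transformation: Matrix to multigraph.}
We work with weighted multigraphs on a vertex set $V$ of size $n$.
An edge $e = \{u,v\}$ of weight $w_e > 0$ has two \emph{arcs}, $(u,v)$ and $(v,u)$, and has matrix $A_e = w_e(\mathbf e_u\mathbf e_v^\top + \mathbf e_v\mathbf e_u^\top)$.
This includes loops, which add $2w_e$ to a diagonal entry.
The matrix of an edge set $X$ is $A_X = \sum_{e \in X} A_e$.
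Every nonnegative symmetric matrix arises in this way, and changing an entry amounts to a deletion and an insertion.

\paragraph{Notation.}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\ray_A(y) = y^\top A y/\|y\|^2$ for the Rayleigh quotient.
Inequalities $\leq$ between vectors or matrices are entrywise, and $\preceq$ is the PSD order.
For nonnegative symmetric $A$ we have $\lambda(A) = \|A\|$, and this quantity is monotone in the entries.
Matrices indexed by a subset of $V$ are padded with zeros when needed.
Logarithms are in base $2$.

\paragraph{Schur complement.}
Let $N$ be nonnegative and symmetric, let $T \subseteq V$ and $F = V \setminus T$, and suppose $\|N_{FF}\| < 1$.
Define
\[ S(N,T) = N_{TT} + N_{TF}(I - N_{FF})^{-1}N_{FT}, \]
so that $I - S(N,T)$ is the Schur complement of $I-N$ onto $T$.
The \emph{extension} of $y \in \mathbb{R}^T$ is the vector $\hat y$ with $\hat y_T = y$ and $\hat y_F = (I-N_{FF})^{-1}N_{FT}\,y$.

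\paragraph{Dynamic setting.}
The matrix starts at zero and undergoes $n^{O(1)}$ updates and queries.
The adversary is adaptive and may see all random bits drawn so far.
We count arithmetic operations on real numbers, including square roots and uniform random draws, at unit cost.
``With high probability'' means with probability $1-n^{-c}$ for an arbitrarily large constant $c$.

\subsection{Folklore lemmas}
\begin{lemma}[Schur test]\label{lem:schurtest}
Consider a matrix $M \geq 0$ and a positive vector $x$ with $Mx \leq \alpha x$ and $M^\top x \leq \beta x$.
Then $\|M\| \leq \sqrt{\alpha\beta}$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $(Mv)_t^2 \leq \alpha x_t \sum_u M(t,u) v_u^2/x_u$.
Summing over $t$ gives $\|Mv\|^2 \leq \alpha\beta\|v\|^2$.
\end{proof}

\begin{lemma}[Elimination preserves the threshold]\label{lem:schur}
Let $S = S(N,T)$ and $b \geq 0$.
\begin{enumerate}[(A)]
\item If $\lambda(S) \leq 1+b$, then $\lambda(N) \leq 1+b$.
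\item If $\ray_S(y) \geq 1-b$, then $\ray_N(\hat y) \geq 1-b$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $v_T = y$, the function $v^\top(N-I)v$ is strictly concave in $v_F$.
It is maximized at $v = \hat y$, where it equals $y^\top(S-I)y$.
For (A), every $v$ satisfies $v^\top(N-I)v \leq b\|v_T\|^2 \leq b\|v\|^2$.
For (B), $\hat y^\top(N-I)\hat y \geq -b\|y\|^2 \geq -b\|\hat y\|^2$.
\end{proof}

\begin{lemma}[Matrix Freedman inequality, {\cite[Corollary 1.3]{Tro11}}]\label{lem:freedman}
Let $Y_0 = 0, Y_1, \ldots$ be a martingale of $n \times n$ real matrices with differences $\Delta_i$.
Suppose that, almost surely, $\|\Delta_i\| \leq R$ for all $i$, and both $\sum_i \E_{i-1}[\Delta_i\Delta_i^\top]$ and $\sum_i \E_{i-1}[\Delta_i^\top \Delta_i]$ have norm at most $\sigma^2$.
Then for all $\tau > 0$,
\[ \Pr\left[\exists i : \|Y_i\| \geq \tau\right] \leq 2n\exp\left(-\frac{\tau^2/2}{\sigma^2 + R\tau/3}\right). \]
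\end{lemma}

\section{Sparsification framework for the top eigenvalue}\label{sec:framework}
This section constructs \Reduce for the threshold $1$.
We first show how to sample, assuming that a suitable vector $x$ is given, and then how to keep the sample current.
Last, we use peeling to remove the assumption.
Throughout, $\eta \in (0,1/10)$ is an accuracy parameter with $\eta \geq n^{-O(1)}$, and
\[ \zeta = \eta^4/64, \qquad J = 1 + \lceil 2/(\eta\zeta)\rceil, \qquad K = \lceil C_0 J^2\eta^{-3}\log n\rceil, \]
where $C_0$ is a sufficiently large constant.

\subsection{Sampling walks by imbalance}\label{sec:sampling}
Fix a \emph{base graph} with at most $m$ edges and matrix $B$, and a positive vector $x$ with $Bx \leq x$.
A set $T$ of \emph{terminals} grows over time.
Base edges may be deleted, but only after both endpoints have become terminals.
The symbol $B$ always denotes the initial matrix.
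Let $B'$ be the matrix of the base edges not yet deleted, and let
\[ S_B = S\big(B'/(1+\eta),\,T\big). \]
This is well defined because $\|B'\| \leq \|B\| \leq 1$ by \cref{lem:schurtest}.

Consider the following Markov chain on the initial base graph.
From $u$, it takes each arc $(u,v)$ of each edge $e$ with probability
\[ \frac{w_e\, x_v}{(1+\eta)\,x_u}, \]
and it dies with the remaining probability.
Its transition matrix $P$ has row sums at most $1/(1+\eta)$.
A \emph{walk from $v$} runs this chain until it dies, picks a deleted edge, or arrives at a terminal after at least one step.
In the last case, the \emph{outcome} of the walk is that terminal, and otherwise there is no outcome.
Let $\pi_v(u)$ be the probability that the outcome is $u$.
Both endpoints of a deleted edge are terminals, so only the first step of a walk can pick one.

The \emph{imbalance} of a pair is $z(t,u) = x_u/x_t$.
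We set
\[ \omega(t,u) = \frac{1}{z(t,u) + 1/z(t,u)}, \qquad\text{so that}\qquad \omega(t,u) = \omega(u,t) \leq \min\left(\frac12, \frac{x_t}{x_u}\right). \]

\begin{algorithm}[h]
\caption{(\SampleRow) Samples the edges that a terminal is responsible for}\label{alg:row}
\textbf{Input:} terminal $t$
\begin{algorithmic}[1]
\State $E_t \gets \emptyset$
\For{$K$ independent walks from $t$}
    \If{the walk has an outcome $u$} add to $E_t$ an edge $\{t,u\}$ of weight $\omega(t,u)/K$
    \EndIf
\EndFor
\State \Return $E_t$
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Walks represent the Schur complement]\label{lem:walks}
Define $C(t,u) = \pi_t(u)\,\omega(t,u)$ for $t,u \in T$.
Then $S_B = C + C^\top$ and $\|S_B\| \leq 1$.
Moreover, the extension of $y \in \mathbb{R}^T$ with respect to $B'/(1+\eta)$ satisfies $\hat y_v = x_v\sum_{u \in T} \pi_v(u)\,y_u/x_u$ for all $v \notin T$.
\end{lemma}
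\begin{proof}
Expand the inverse in the definition of $S_B$ as a geometric series.
Then $S_B(t,u)$ is a sum over the sequences of undeleted arcs from $t$ to $u$ with no terminal in the interior, and each contributes $\prod_e w_e/(1+\eta)$.
The chain follows such a sequence with probability equal to this product times $x_u/x_t$, since the ratios telescope.
Hence $\pi_t(u) = S_B(t,u)\,z(t,u)$, and
\[ C(t,u) + C(u,t) = S_B(t,u)\big(z(t,u) + 1/z(t,u)\big)\,\omega(t,u) = S_B(t,u). \]
Since $\sum_u \pi_t(u) \leq 1$, we have $S_B\, x_T \leq x_T$, and \cref{lem:schurtest} gives $\|S_B\| \leq 1$.
The same expansion, started from $v \notin T$, gives the formula for $\hat y_v$.
\end{proof}

Many terminals may send their walks to the same vertex.
The next lemma controls this effect in a way that does not depend on $T$.

\begin{lemma}[Column bound]\label{lem:column}
Let $\Gamma = \sum_{j \geq 1} P^j$.
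At all times, $\pi_v(u) \leq \Gamma(v,u)$ for all $v,u$.
Moreover, $\sum_v x_v^2\,\Gamma(v,u) \leq x_u^2/\eta$ for all $u$.
\end{lemma}
\begin{proof}
The first claim holds because $\Gamma(v,u)$ is the expected number of visits to $u$ by the unstopped chain.
Since $B$ is symmetric, $x_v^2P(v,u) = x_u^2P(u,v)$, and the same identity holds for all powers of $P$.
Thus $\sum_v x_v^2\Gamma(v,u) = x_u^2\sum_v\Gamma(u,v) \leq x_u^2\sum_{j\geq1}(1+\eta)^{-j} = x_u^2/\eta$.
\end{proof}

\subsection{Keeping the samples current}\label{sec:monitor}
The distribution $\pi_t$ changes as terminals are added and edges are deleted.
We detect this through a quantity that only decreases.
The \emph{score} of a walk is the number of steps it attempts, including the step at which it stops, except that the score is $0$ if the first step picks a deleted edge.
Let $h(v)$ be the expected score of a walk from $v$, and let $\del(v)$ be the probability that the first step from $v$ picks a deleted edge.
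Conditioning on the first step shows that $h = \Phi h$, where
\[ (\Phi g)(v) = 1 - \del(v) + \sum_{u \notin T} P(v,u)\,g(u). \]

The \emph{monitor} stores $\tilde h(v)$ and $(\Phi\tilde h)(v)$ for every vertex of the base graph, starting from $\tilde h = 2/\eta$.
At the start and after every change, it runs the following loop:
\begin{center}
while some $v$ has $(\Phi\tilde h)(v) \leq \tilde h(v) - \zeta$, decrease $\tilde h(v)$ by $\zeta$.
\end{center}
We only look at the monitor when this loop has finished.

\begin{lemma}[Monitor]\label{lem:monitor}
Each value $\tilde h(v)$ changes at most $J-1$ times, and the monitor takes $O(mJ)$ total time.
If $\tilde h(t)$ has the same value at two moments, then the distributions $\pi_t$ and $\pi_t'$ at these moments satisfy $\|\pi_t - \pi'_t\|_1 \leq \eta^3/16$.
\end{lemma}
\begin{proof}
We claim that $0 \leq \Phi\tilde h \leq \tilde h$ always holds.
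Initially, $\Phi\tilde h \leq 1 + \frac{2}{\eta(1+\eta)} \leq 2/\eta$.
Adding a terminal, deleting an edge and decreasing $\tilde h$ can only decrease $\Phi\tilde h$, and the loop never takes $\tilde h(v)$ below $(\Phi\tilde h)(v)$.
So the claim holds, and each $\tilde h(v)$ decreases at most $2/(\eta\zeta)$ times.
Decreasing $\tilde h(v)$, or making $v$ a terminal, changes $\Phi\tilde h$ only at the neighbors of $v$.
This gives the time bound.

Let $Q$ be $P$ with the columns in $T$ set to zero.
From $h = \Phi h$ we get $\tilde h - h = \sum_{j \geq 0}Q^j(\tilde h - \Phi\tilde h)$.
When the loop has finished, $0 \leq \tilde h - \Phi\tilde h \leq \zeta$, and therefore
\[ 0 \leq \tilde h - h \leq \zeta(1+\eta)/\eta \leq 2\zeta/\eta. \]
So $h(t)$ drops by at most $2\zeta/\eta$ between the two moments.

Couple the walks from $t$ at the two moments by using the same trajectory of the chain.
The later walk has a score no larger than the earlier one.
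Their outcomes can differ only if a new terminal stops the later walk at an earlier step, or if the first edge was deleted in between.
In both cases the score drops by at least $1$.
Hence the outcomes differ with probability at most $2\zeta/\eta$, and $\|\pi_t - \pi_t'\|_1 \leq 4\zeta/\eta = \eta^3/16$.
\end{proof}

We use the following \emph{resampling rule}.
After the monitor's loop has finished, replace $E_t$ by a fresh call to $\SampleRow(t)$ for every terminal $t$ that is new or whose value $\tilde h(t)$ has changed.
All other sets $E_t$ stay as they are.
A terminal outside the base graph has $\pi_t = 0$ and $E_t = \emptyset$.
By \cref{lem:monitor}, each terminal is sampled at most $J$ times.

\begin{theorem}\label{thm:sample}
Consider a base graph and a vector $x$ as above, with terminals and deletions chosen by an adaptive adversary.
Under the resampling rule, with high probability, $\left\|\sum_{t \in T}A_{E_t} - S_B\right\| \leq \eta$ holds after every change.
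\end{theorem}
\begin{proof}
Let $\tilde C(t,u)$ be the total weight of the edges $\{t,u\}$ in $E_t$, so that $\sum_t A_{E_t} = \tilde C + \tilde C^\top$.
Let $\pi_t^{\circ}$ be the distribution from which the current $E_t$ was drawn, and let $C^\circ(t,u) = \pi^\circ_t(u)\,\omega(t,u)$.
By \cref{lem:walks}, it suffices to show that $\|C^\circ - C\|$ and $\|\tilde C - C^\circ\|$ are both at most $\eta/4$.

\paragraph{Error from stale distributions.}
Let $M$ be the entrywise absolute value of $C^\circ - C$.
Using $\omega(t,u) \leq x_t/x_u$ together with \cref{lem:monitor,lem:column},
\[ \sum_u M(t,u)\,x_u \leq x_t\|\pi_t^\circ - \pi_t\|_1 \leq \frac{\eta^3}{16}\,x_t,
\qquad
\sum_t M(t,u)\,x_t \leq \sum_t \Gamma(t,u)\frac{x_t^2}{x_u} \leq \frac{x_u}{\eta}. \]
By \cref{lem:schurtest}, $\|C^\circ - C\| \leq \|M\| \leq \eta/4$.

\paragraph{Error from sampling.}
Fix $j \leq J$.
Consider, in the order in which they are drawn, all walks that belong to the $j$th sample of their starting terminal.
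For such a walk from $t$, let $Z = \frac{\omega(t,u)}{K}\mathbf e_t\mathbf e_u^\top$ if its outcome is $u$, and let $Z = 0$ if it has no outcome.
Let $\Delta = Z - \E[Z]$, where expectations are conditioned on everything that happened before the walk.
The running sum $Y^{(j)}$ of these matrices is a martingale with $\|\Delta\| \leq 1/K$, and
\[ \E[\Delta\Delta^\top] \preceq \E[ZZ^\top] \preceq \frac{\mathbf e_t\mathbf e_t^\top}{4K^2},
\qquad
\E[\Delta^\top\Delta] \preceq \E[Z^\top Z] \preceq \frac{1}{K^2}\sum_u \Gamma(t,u)\frac{x_t^2}{x_u^2}\,\mathbf e_u\mathbf e_u^\top. \]
Each $t$ contributes at most $K$ walks.
By \cref{lem:column}, both sums of conditional variances have norm at most $1/(\eta K)$, whatever the adversary does.
Apply \cref{lem:freedman} with $\tau = \eta/(4J)$.
The probability that $\|Y^{(j)}\|$ ever reaches $\tau$ is at most $2n\exp(-\tau^2\eta K/4)$.
By the choice of $K$, with high probability this happens for no $j$.

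Let $\Pi_j$ be the coordinate projection onto the terminals that currently use their $j$th sample.
For such a terminal $t$, row $t$ of $\tilde C - C^\circ$ equals row $t$ of $Y^{(j)}$.
Hence $\tilde C - C^\circ = \sum_{j \leq J}\Pi_jY^{(j)}$, which has norm at most $J\tau = \eta/4$.
\end{proof}

\subsection{Combining peeling with sampling}
It remains to find a base graph and a vector $x$.
\cref{alg:peel} either finds them by removing few edges, or returns a certificate.
In it, $\one$ is the indicator vector of the non-isolated vertices of $G$, and $x$ is set to $1$ on all other vertices.

\begin{algorithm}[h]
\caption{(\Peel) Removes few edges or certifies a large eigenvalue}\label{alg:peel}
\textbf{Input:} graph $G$ with matrix $A$, integer $k \geq 1$
\begin{algorithmic}[1]
\State $X \gets \emptyset$, $r \gets \lceil \eta^{-1}\log n\rceil$
\Loop
    \State $B \gets A - A_X$, and $a_j \gets B^j\one$ for $j = 0,\ldots,r+1$
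    \If{$\|a_{r+1}\| \leq 1$}\label{line:low} \Return $X$ and $x = a_0 + \cdots + a_r$
    \EndIf
    \State $p \gets a_r/\|a_r\|$, $q \gets a_{r+1}/\|a_{r+1}\|$, and $y_v \gets \sqrt{(p_v^2+q_v^2)/2}$ for all $v$\label{line:y}
    \State $s_e \gets q^\top A_e\,p\,/\,q^\top Bp$ for every edge $e \notin X$
    \State $X' \gets \{e \notin X : s_e > \eta/k\}$
    \If{$\sum_{e \in X'}s_e \leq \eta$}\label{line:high} \Return the certificate $y$
    \EndIf
    \State $X \gets X \cup X'$
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{lemma}[One round of peeling]\label{lem:round}
Consider one iteration of \cref{alg:peel}.
\begin{enumerate}[(A)]
\item If it returns on line~\ref{line:low}, then $x$ is positive and $Bx \leq x$.
\item Otherwise, $q^\top Bp \geq 1-\eta$, the vector $y$ has unit norm, and $y^\top A'y \geq q^\top A'p$ for every nonnegative symmetric matrix $A'$.
\item If it does not return, then $|X'| \leq k/\eta$, and the next iteration has a value of $\|a_{r+1}\|^2$ that is smaller by a factor of at least $1-\eta$.
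\end{enumerate}
\end{lemma}
\begin{proof}
For (A), every entry of $a_{r+1}$ is at most $1$, so $Bx = x - \one + a_{r+1} \leq x$ on the non-isolated vertices.
On the others, $Bx$ is zero.

For (B), we have $\|a_j\|^2 = a_{j-1}^\top a_{j+1} \leq \|a_{j-1}\|\|a_{j+1}\|$.
So the ratios $\|a_{j+1}\|/\|a_j\|$ are nondecreasing in $j$.
Their product over $j = 0,\ldots,r$ exceeds $n^{-1/2}$, and hence
\[ q^\top Bp = \|a_{r+1}\|/\|a_r\| \geq n^{-1/(2r+2)} \geq 1-\eta. \]
Clearly $\|y\| = 1$.
Cauchy--Schwarz gives $y_uy_v \geq (p_uq_v + q_up_v)/2$, which implies $y^\top A'y \geq q^\top A'p$.

For (C), the shares $s_e$ are nonnegative and sum to $1$, so $|X'| \leq k/\eta$.
Let $B_1 = B - A_{X'}$.
Since $0 \leq B_1 \leq B$,
\[ \|B_1^{r+1}\one\|^2 = (B_1^{r+1}\one)^\top B_1(B_1^r\one) \leq a_{r+1}^\top B_1a_r = \Big(1 - \sum_{e \in X'}s_e\Big)\|a_{r+1}\|^2 \leq (1-\eta)\|a_{r+1}\|^2. \qedhere \]
\end{proof}

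\begin{lemma}[Few edges or a lasting certificate]\label{lem:peel}
Consider a graph $G$ with at most $m \leq n^2$ edges, each of weight at most $n^{O(1)}$.
In $m\cdot\poly(\log n/\eta)$ time, \Peel returns one of the following:
\begin{enumerate}[(A)]
\item a unit vector $y \geq 0$ with $y^\top A'y \geq 1-3\eta$ for the matrix $A'$ of every graph obtained from $G$ by at most $k$ deletions and any number of insertions;
\item a set $X$ of $O(k\eta^{-3}\log^2 n)$ edges and a positive vector $x$ with $(A - A_X)x \leq x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Initially $\|a_{r+1}\|^2 \leq n\|A\|^{2r+2} \leq n^{O(r)}$.
By \cref{lem:round}(C), there are $O(r\log n/\eta) = O(\eta^{-2}\log^2 n)$ iterations.
Each takes $O(rm)$ time and adds at most $k/\eta$ edges to $X$.
If the algorithm returns on line~\ref{line:low}, then (B) holds.

Suppose that it returns on line~\ref{line:high}.
The edges of $X'$ have total share at most $\eta$.
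Any $k$ edges outside $X \cup X'$ have total share at most $\eta$ as well.
So the edges of $B$ that survive in $A'$ have total share at least $1-2\eta$.
By \cref{lem:round}(B), $y^\top A'y \geq q^\top A'p \geq (1-2\eta)(1-\eta) \geq 1-3\eta$.
\end{proof}

We can now state \Reduce (\cref{alg:reduce}).
It maintains an output graph $H$ that is empty between phases.
The peeled edges and the edges inserted during the phase are called \emph{direct}.
They bypass the sampling and are copied to $H$.

\begin{algorithm}[h]
\caption{(\Reduce) One phase of $k$ updates}\label{alg:reduce}
\textbf{Input:} dynamic graph $G$, phase length $k$
\begin{algorithmic}[1]
\State run $\Peel(G,k)$
\If{it returns a certificate $y$} store $y$, leave $H$ empty, and mark the phase \emph{certified}
\Else
    \State take $G \setminus X$ as the base graph, and let $T$ be the set of endpoints of $X$
    \State copy every $e \in X$ to $H$ with weight $w_e/(1+\eta)$
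    \State start the monitor, and add $E_t = \SampleRow(t)$ to $H$ for every $t \in T$
    \For{each of the next $k$ updates, to an edge $e$}
        \State add the endpoints of $e$ to $T$
        \If{$e$ is inserted} copy $e$ to $H$ with weight $w_e/(1+\eta)$
        \ElsIf{$e$ is direct} delete its copy from $H$
        \Else{} mark the base edge $e$ as deleted
        \EndIf
        \State run the monitor and the resampling rule, replacing the affected sets $E_t$ in $H$
    \EndFor
    \State delete all edges of $H$
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:reduce}
Consider a dynamic graph $G$ with at most $m \leq n^2$ edges, each of weight at most $n^{O(1)}$, and let $A$ be its current matrix.
There is an integer $\gamma = \poly(\log n/\eta)$, $\gamma \geq 2$, for which a phase of \Reduce satisfies the following with high probability, against an adaptive adversary.
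\begin{enumerate}[(A)]
\item The phase takes at most $\gamma(m+k)$ time and makes at most $\gamma k$ insertions and deletions in $H$.
If $G$ is empty at the start, then its first $k'$ updates cost at most $\gamma k'$ time and changes.
\item If the phase is certified, then $\ray_A(y) \geq 1-3\eta$ throughout.
\item Otherwise, all edges of $H$ have both endpoints in $T$, and after every update
\[ \left\|A_H - S\big(A/(1+\eta),T\big)\right\| \leq \eta \qquad\text{and}\qquad \|A_H\| \leq \|A\| + 2. \]
\end{enumerate}
\end{theorem}
\begin{proof}
We have $|T| \leq 2|X| + 2k$.
At most $|X| + k + |T|JK$ edges are ever inserted into $H$, and each is deleted once.
This bound on the number of changes holds deterministically.
One step of a walk takes $O(\log n)$ time by binary search in precomputed prefix sums.
Each step kills the walk with probability at least $\eta/2$, so with high probability all walks have $O(\log n/\eta)$ steps.
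With \cref{lem:monitor,lem:peel}, this proves the first part of (A).
If $G$ starts empty, then the base graph is empty and all edges are direct, which gives the second part.
Part (B) is \cref{lem:peel}(A).

For (C), let $D$ be the current set of direct edges, so that $A = A_D + B'$.
Since $A_D$ is supported on $T \times T$,
\[ S\big(A/(1+\eta),T\big) = \frac{A_D}{1+\eta} + S_B, \qquad\text{while}\qquad A_H = \frac{A_D}{1+\eta} + \sum_{t\in T}A_{E_t}. \]
The first bound is now \cref{thm:sample}.
The second follows from $\|A_D\| \leq \|A\|$ and $\|S_B\| \leq 1$.
\end{proof}

\section{Fully dynamic algorithms}\label{sec:dynamic}
We first stack copies of \Reduce to compare $\lambda(A)$ with one threshold.
We then show how to recover a vector, and finally run all thresholds in parallel.
Given $\eps \in [1/n,1/2]$, set $\eta = \eps/(100\log n)$, let $\gamma$ be as in \cref{thm:reduce}, and let
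\[ \rho = 2^{\lceil\sqrt{\log n\cdot\log\gamma}\,\rceil}, \qquad \kappa = 2\gamma\rho. \]
Define $m_0 = n^2$, and as long as $m_i \geq \kappa$, define $k_i = \lceil m_i/\kappa\rceil$ and $m_{i+1} = \gamma k_i$.
Let $L$ be the first index with $m_L < \kappa$.
Since $m_{i+1} \leq m_i/\rho$,
\[ L \leq 2\sqrt{\log n/\log\gamma} + 1 \leq 3\log n. \]
Also $\log\gamma = O(\log(\eps^{-1}\log n)) = O(\log n)$, so every quantity of the form $\kappa\cdot\gamma^{O(L+1)}$ is at most
\[ \mathcal T = 2^{O\left(\sqrt{\log n\,\cdot\,\log(\eps^{-1}\log n)}\right)}. \]

\subsection{Warm-up: A single threshold}
\begin{lemma}\label{lem:threshold}
Consider a dynamic nonnegative symmetric matrix $A$ with entries at most $n^{O(1)}$.
There is an algorithm with amortized update time $\mathcal T$ that reports \High or \Low after every update.
With high probability, \Low implies $\lambda(A) \leq (1+\eta)^{2L}$ and \High implies $\lambda(A) \geq 1-(L+3)\eta$.
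\end{lemma}
\begin{proof}
We maintain graphs $G_0,\ldots,G_L$ with matrices $A_0 = A, A_1,\ldots,A_L$.

\paragraph{Algorithm description.}
Level $i < L$ runs \Reduce on $G_i$ in consecutive phases of $k_i$ updates, and its output graph is $G_{i+1}$.
After each of its updates, level $L$ runs the first iteration of \Peel on $G_L$ up to line~\ref{line:y}.
If it reaches that line, we call level $L$ certified and store $y$.
We report \High if some level is certified, and \Low otherwise.

By \cref{thm:reduce}(A), $G_i$ never has more than $m_i$ edges.
Every edge weight in $G_{i+1}$ is at most $1$ or at most a weight in $G_i$.
So \cref{thm:reduce} applies at every level.
It allows adaptive inputs, so it does not matter that $G_i$ depends on the randomness of earlier levels.
There are polynomially many phases, and we take a union bound over them.

\paragraph{Algorithm running time.}
Suppose that $G_i$ has received $U_i$ updates.
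The first phase of level $i$ starts from the empty graph.
We charge every later phase to the $k_i$ updates of the phase before it, and note that $m_i \leq \kappa k_i$.
By \cref{thm:reduce}(A), level $i$ spends $O(\gamma\kappa U_i)$ time, and $U_{i+1} \leq 2\gamma U_i$.
Level $L$ spends $O(\gamma\kappa)$ time per update, since it has fewer than $\kappa$ edges.
The total is $O(\gamma\kappa(2\gamma)^LU_0)$.

\paragraph{Algorithm approximation.}
Suppose that no level is certified.
By \cref{lem:round}(A) and \cref{lem:schurtest}, $\lambda(A_L) \leq 1$.
If $\lambda(A_{i+1}) \leq \mu$ with $\mu \geq 1$, then \cref{thm:reduce}(C) and \cref{lem:schur}(A) give $\lambda(A_i) \leq (1+\eta)(\mu+\eta) \leq (1+\eta)^2\mu$.
Hence $\lambda(A) \leq (1+\eta)^{2L}$.

Otherwise, let $\ell$ be the first certified level.
Its certificate has Rayleigh quotient at least $1-3\eta$ in $A_\ell$, by \cref{thm:reduce}(B), or by \cref{lem:round}(B) if $\ell = L$.
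Let $i < \ell$, and suppose that $y \geq 0$ has $\ray_{A_{i+1}}(y) \geq 1-b$, where $b \geq 0$ and $b + \eta < 1$.
The matrix $A_{i+1}$ is supported on the terminals of level $i$, so restricting $y$ to them does not lower the quotient.
Let $\hat y$ be the extension of this restriction with respect to $A_i/(1+\eta)$.
By \cref{thm:reduce}(C) and \cref{lem:schur}(B),
\begin{equation}\label{eq:lift}
\ray_{A_i}(\hat y) \geq \ray_{A_i/(1+\eta)}(\hat y) \geq 1-b-\eta.
\end{equation}
After $\ell \leq L$ such steps, we obtain $\lambda(A) \geq 1-(L+3)\eta$.
\end{proof}

\subsection{Eigenvector queries}
The last argument constructs a vector level by level.
We cannot afford to write it down, but its coordinates can be estimated by walks.

\begin{lemma}\label{lem:vector}
Suppose that the algorithm of \cref{lem:threshold} reports \High and that $\lambda(A) \leq 2$.
Then, until the next update, it can answer coordinate queries to one fixed vector $y \geq 0$ in time $\mathcal T$ each, where $\ray_A(y) \geq 1-(2L+3)\eta$ with high probability.
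\end{lemma}
\begin{proof}
Let $\ell$ be the first certified level.
By \cref{thm:reduce}(C), $\|A_i\| \leq \Lambda := 2L+2$ for all $i \leq \ell$.
Set $\xi = \eta/(4\Lambda)$ and $K' = \lceil 4/(\eta\xi^2)\rceil$.

\paragraph{Algorithm description.}
Let $y^{(\ell)}$ be the certificate of level $\ell$.
For $i < \ell$, we define $y^{(i)}$ from $y^{(i+1)}$, using the terminals $T$, the vector $x$ and the walks of level $i$.
For $v \in T$, let $y^{(i)}_v = y^{(i+1)}_v$.
For $v \notin T$, a \emph{trial} runs a fresh walk from $v$.
Its value is $x_v\,y^{(i+1)}_u/x_u$ if the outcome is $u$, and $0$ if there is no outcome.
Let $y^{(i)}_v$ be the median of $\Theta(\log n)$ averages of $K'$ trials each.
We output $y = y^{(0)}$.
Coordinates are computed only when needed and are cached until the next update, so all answers refer to the same vector.

\paragraph{Algorithm running time.}
One coordinate at level $i$ requires $O(K'\log n) = \poly(\log n/\eta)$ walks, and at most one coordinate at level $i+1$ per walk.
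A query therefore takes $(\log n/\eta)^{O(L+1)} \leq \mathcal T$ time.

\paragraph{Algorithm approximation.}
Condition on $y^{(i+1)}$, let $f$ be its restriction to $T$, and let $\hat f$ be the extension of $f$.
All edges of $G_i$ at non-terminals are undeleted base edges, so \cref{lem:walks} applies to $\hat f$.
It shows that a trial from $v$ has mean $\hat f_v$.
Its second moment is $\sigma_v^2 = x_v^2\sum_u\pi_v(u)f_u^2/x_u^2$, and \cref{lem:column} gives $\sum_v\sigma_v^2 \leq \|f\|^2/\eta$.

By Chebyshev's inequality, each average is within $2\sigma_v/\sqrt{K'}$ of $\hat f_v$ with probability at least $3/4$.
With high probability, the same is true of the median for every $v$.
In that case,
\[ \|y^{(i)} - \hat f\|^2 \leq \frac{4\|f\|^2}{\eta K'} \leq \xi^2\|\hat f\|^2. \]
The unit vectors in the directions of $y^{(i)}$ and $\hat f$ are then at distance at most $2\xi$.
So their Rayleigh quotients in $A_i$ differ by at most $4\Lambda\xi = \eta$.
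Together with \eqref{eq:lift}, each level loses at most $2\eta$.
\end{proof}

\subsection{Full dynamic algorithm}
\begin{theorem}\label{thm:main}
Consider an $n \times n$ symmetric matrix $A$ whose nonzero entries lie in $[1,U]$, where $U \leq n^{O(1)}$, and let $\eps \in [1/n,1/2]$.
There is a randomized algorithm that processes entry updates in amortized time
$\mathcal T = 2^{O(\sqrt{\log n\cdot\log(\eps^{-1}\log n)})}$
and maintains a number $\tilde\lambda \in [(1-\eps)\lambda(A), (1+\eps)\lambda(A)]$.
Between updates, if $A \neq 0$, it returns in time $\mathcal T$ any requested coordinate of a fixed nonzero vector $y \geq 0$ with $\ray_A(y) \geq (1-\eps)\lambda(A)$.
All guarantees hold with high probability against an adaptive adversary.
\end{theorem}
\begin{proof}
If $A = 0$, we output $0$.
Otherwise, $1 \leq \lambda(A) \leq nU$.

\paragraph{Algorithm description.}
We run the algorithm of \cref{lem:threshold} on $A/\theta$ for $\theta = \frac14(1+\eta)^j$, $j = 0,1,\ldots$, up to the first value that exceeds $2nU$.
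We let $\tilde\lambda$ be the largest $\theta$ that reports \High.
Vector queries are sent to that instance.

\paragraph{Algorithm running time.}
There are $O(\log n/\eta)$ instances, and this factor is absorbed in $\mathcal T$.

\paragraph{Algorithm approximation.}
By the choice of $\eta$, we have $(1+\eta)^{2L+1} \leq 1+\eps/10$ and $(2L+3)\eta \leq \eps/10$.
So the smallest threshold reports \High and the largest reports \Low.
In particular, $\tilde\lambda$ exists and the threshold $(1+\eta)\tilde\lambda$ reports \Low.
By \cref{lem:threshold},
\[ (1-\eps/10)\tilde\lambda \leq \lambda(A) \leq (1+\eps/10)\tilde\lambda. \]
This proves the claim about $\tilde\lambda$, and shows that \cref{lem:vector} applies to $A/\tilde\lambda$.
That lemma gives $\ray_A(y) \geq (1-\eps/10)\tilde\lambda \geq (1-\eps)\lambda(A)$.
\end{proof}

\begin{corollary}\label{cor:singular}
Consider a matrix $R$ with at most $n$ rows and columns whose nonzero entries lie in $[1,n^{O(1)}]$.
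With the time and probability guarantees of \cref{thm:main}, one can maintain a $(1\pm\eps)$-approximation of $\|R\|$, and give query access to a nonzero $q \geq 0$ with $\|Rq\| \geq (1-\eps)\|R\|\|q\|$.

The same holds for the top eigenvalue and eigenvector of a sum of at most $n^{O(1)}$ terms $vv^\top$, where $v \in \mathbb{R}^n$ has its nonzero entries in $[1,n^{O(1)}]$.
Inserting or deleting a term takes $\nnz(v)\cdot\mathcal T$ amortized time.
\end{corollary}
\begin{proof}
Apply \cref{thm:main} to $A = \left(\begin{smallmatrix}0 & R\\ R^\top & 0\end{smallmatrix}\right)$, for which $\lambda(A) = \|R\|$.
Write $y = (p,q)$.
If $R \neq 0$, then
\[ 2p^\top Rq \geq (1-\eps)\|R\|(\|p\|^2+\|q\|^2) > 0. \]
So $p$ and $q$ are nonzero, and $\|p\|\|Rq\| \geq (1-\eps)\|R\|\|p\|\|q\|$.
For the second claim, let the vectors $v$ be the rows of $R$, so that the sum is $R^\top R$, and use accuracy $\eps/3$.
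\end{proof}

\section{Conditional lower bounds}\label{sec:lower}
We use the following consequence of the OMv conjecture, due to Henzinger, Krinninger, Nanongkai and Saranurak~\cite{HKNS15}.
Suppose that a $d \times d$ Boolean matrix $M$ may be preprocessed in polynomial time, and then $d$ pairs $(u,v)$ of Boolean vectors arrive one at a time.
For no constant $\delta > 0$ can an algorithm decide for each pair, before seeing the next, whether $u^\top Mv > 0$, in total time $O(d^{3-\delta})$ and with error probability at most $1/3$.
Both reductions below follow the triangle-detection pattern of~\cite{HKNS15}.

\begin{theorem}\label{thm:lower}
Assume the OMv conjecture, and let $\delta > 0$ and $c \in (0,10]$ be constants.
\begin{enumerate}[(A)]
\item No algorithm with amortized update time $O(n^{1-\delta})$ distinguishes spectral radius $0$ from spectral radius at least $1$ in a dynamic directed graph.
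\item No algorithm with amortized update time $O(n^{c/10-\delta})$ maintains a $(1\pm n^{-c})$-approximation of $\lambda(A)$ for the matrices of \cref{thm:main}.
\end{enumerate}
\end{theorem}
\begin{proof}
In both cases, there is a vertex for each row and each column of $M$, and one more vertex $s$.
Building the graph takes $O(d^2)$ updates, and each pair $(u,v)$ takes $O(d)$ updates.

For (A), use an arc from row $i$ to column $j$ if $M_{ij} = 1$, from $s$ to row $i$ if $u_i = 1$, and from column $j$ to $s$ if $v_j = 1$.
If $u^\top Mv = 0$, the graph is acyclic and has spectral radius $0$.
Otherwise it has a cycle, and the spectral radius is at least $1$.

For (B), let $d = \lfloor n^{c/10}/3\rfloor$ and $W = 100d^3$, and pad with isolated vertices.
Let
\[ b = \begin{pmatrix}u\\ v\end{pmatrix}, \qquad Q = \begin{pmatrix}0 & M\\ M^\top & 0\end{pmatrix}, \qquad A = \begin{pmatrix}W & b^\top\\ b & Q\end{pmatrix}. \]
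We have $\|Q\| \leq d$, $\|b\|^2 \leq 2d$, and $\lambda := \lambda(A) \geq W$.
Eliminating all vertices but $s$ from the eigenvalue equation gives
\[ \lambda = W + \frac{\|b\|^2}{\lambda} + \frac{2u^\top Mv}{\lambda^2} + \sum_{j\geq2}\frac{b^\top Q^jb}{\lambda^{j+1}}. \]
Hence $\lambda - W \leq 4d/W$, and so $0 \leq \|b\|^2/W - \|b\|^2/\lambda \leq 8d^2/W^3$.
The last sum lies in $[0, 4d^3/W^3]$.
It follows that $\lambda - W - \|b\|^2/W$ is at most $0.04/W^2$ if $u^\top Mv = 0$, and at least $0.92/W^2$ otherwise.
A $(1\pm n^{-c})$-approximation has additive error at most $2Wd^{-10}$, which is below $0.4/W^2$ for large $d$.
So it decides each pair, in total time $O(d^2n^{c/10-\delta}) = d^{3-\Omega(1)}$.
\end{proof}

\end{document}
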